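\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Leb}{Leb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Differentiability of the time and isoperimetric constants]{Differentiability of the time and isoperimetric constants in percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how two constants attached to a random environment depend on its law. For supercritical bond percolation on $\Z^2$, we prove that the Cheeger constant and the support function of the Wulff shape are continuously differentiable in $p$ on the whole interval $(1/2,1)$. For first-passage percolation on $\Z^d$, $d\ge2$, we prove that the time constant is continuously differentiable, in every direction, along smooth families of bounded useful laws with two atoms or an absolutely continuous part. Continuity is due to Cox and Kesten and to Garet, Marchand, Procaccia and Th\'eret. The best previous estimates were Lipschitz bounds.
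\end{abstract}

\maketitle

\section{Introduction}

Garet, Marchand, Procaccia and Th\'eret \cite{GMPT} showed that two quantities vary continuously with the law of the environment: the Cheeger constant of the planar infinite cluster, and the time constant of first-passage percolation. This paper is about their derivatives. We present each object in turn, with the corresponding result.

\subsection{The Cheeger constant of the infinite cluster in dimension 2}

Let $\mathcal C_\infty$ be the infinite cluster of bond percolation on $\Z^2$ with parameter $p>1/2$. Let $\varphi_n(p)$ be the modified Cheeger constant of $\mathcal C_\infty$ in $[-n,n]^2$, as in \cite{BLPR,GMPT}. It is the least ratio of open edge boundary to volume among sets containing at most half of the vertices. Biskup, Louidor, Procaccia and Rosenthal \cite{BLPR} proved that $n\varphi_n(p)$ converges to a constant $\Phi(p)$, and that the rescaled optimizers approach a Wulff shape $\widehat W_p$ of unit area. Both depend continuously on $p$ by \cite[Theorem 1.1]{GMPT}. Dembin \cite{D2} then obtained Lipschitz bounds for the isoperimetric problem on compact subintervals of $(p_c,1)$.

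\begin{theorem}\label{thm:cheeger}
The function $\Phi$ is continuously differentiable on $(1/2,1)$. The support function of $\widehat W_p$ has a derivative in $p$, which is jointly continuous on $(1/2,1)\times\R^2$.
\end{theorem}

The second assertion cannot be extended to $p=1$. By \cite{BGT} and Lemma \ref{lem:dual} below, the norm defining the shape has a square-root singularity there.

\subsection{First-passage percolation in dimension $d\ge2$}

Give the edges of $\Z^d$ independent passage times with law $G$, and let $\mu_G$ be the time constant. Its continuity in $G$ was proved in \cite{CK,Ke} and extended to infinite passage times in \cite{GMPT}. For the chemical distance, Dembin \cite{D1} obtained the modulus $\eps|\log\eps|$ and Cerf and Dembin \cite{CD} a Lipschitz bound, which was generalized in \cite{CNN}. Kubota and Takei \cite{KT} proved a Lipschitz bound for Bernoulli passage times. Differentiability in the \emph{direction} is a different question, recently treated in the plane in \cite{OAI,JRS}.

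Let $t_{\min}$ be the minimum of the support of $G$. As in \cite{BK93}, the law $G$ is \emph{useful} if $G(\{0\})<p_c(d)$ when $t_{\min}=0$, and $G(\{t_{\min}\})<\vec p_c(d)$ when $t_{\min}>0$. Here $\vec p_c(d)$ is the threshold of oriented bond percolation. We fix a reference law $G_*$ such that
\begin{equation}\label{hyp}
\begin{gathered}
G_*\text{ is supported in }[0,M],\ M<\infty,\text{ and for some }\delta>0,\\
G_*\text{ and its translate by $\delta$ are not mutually singular.}
\end{gathered}
\end{equation}
The second condition holds as soon as $G_*$ has two atoms or a nonzero absolutely continuous part.

\begin{theorem}\label{thm:time}
Let $d\ge2$ and let $U$ be open in a Euclidean space. Let $G_s=f_sG_*$, $s\in U$, be useful probability measures, where $s\mapsto f_s$ is a $C^1$ map into $L^\infty(G_*)$ and each $f_s$ is bounded away from zero. Then, for every $x\in\R^d$, the function $s\mapsto\mu_{G_s}(x)$ is differentiable, and its gradient is jointly continuous in $(s,x)$.
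\end{theorem}

\begin{coro}\label{cor}
Let $0\le a<b<\infty$ and $G_p=p\delta_a+(1-p)\delta_b$. In every direction, $p\mapsto\mu_{G_p}(x)$ is $C^1$ on $(0,p_c(d))$ if $a=0$, and on $(0,\vec p_c(d))$ if $a>0$.
\end{coro}

It matters that the masses vary and not the positions of the atoms, since shifting the passage times can produce points of non-differentiability \cite{SZ}. One would like Theorem \ref{thm:time} for all the laws allowed in \cite{GMPT}. We do not reach this: unbounded or infinite passage times, and laws that are not useful, remain outside our proof. Theorem \ref{thm:cheeger} needs no extra hypothesis.

\subsection{Idea of the proofs}

A derivative in $s$ is the average along a geodesic of the cost of avoiding an edge. We must show that this cost is essentially local, and that all long geodesics in a given direction have the same local averages.

Locality comes from an anti-concentration estimate for the weights on a geodesic, given the rest of the environment (Section \ref{sec:resampling}). The estimate also shows that passage times fluctuate polynomially. This lets us find scales at which a large gain of time has probability bounded below, while connections cost little (Sections \ref{sec:lower} and \ref{sec:scale}). We then cut two independent environments along a hyperplane and insert the same slab, containing such a gain, into both. The two geodesics are forced to share a long segment, so their averages agree (Section \ref{sec:averages}). Sections \ref{sec:time} and \ref{sec:cheeger} contain the proofs of the two theorems.

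Several ideas are borrowed. The overall strategy is in the spirit of the rounding of first-order transitions by Aizenman and Wehr \cite{AW}, and of the modification argument of van den Berg and Kesten \cite{BK93}. Exchanging pieces of two height functions is familiar from \cite{Sh}. Section \ref{sec:lower} combines Kesten's martingale method \cite{Ke93} with a change of measure, and is motivated by the comparison of variance and one-sided deviations in \cite{PV}. Section \ref{sec:scale} uses Alexander's convex hull argument \cite{Al} and record scales as in \cite{BSS}. Chaining of endpoints together with counting by disjoint occurrence also appears in \cite{OAI}.

\section{Definitions and preliminary results}

Until Section \ref{sec:cheeger} we fix $s_0\in U$ and write $G=G_{s_0}$, $\mu=\mu_G$. The passage times $t_e$ have law $G$ unless stated otherwise. The constants $c,C>0$ may change from line to line.

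\subsection{Paths and geodesics}

Paths are self-avoiding. A path $\pi$ has $|\pi|$ edges, displacement $\Delta\pi$ and passage time $T(\pi)$. For $p,q\in\R^d$, the passage time $T(p,q)$ is defined by rounding the coordinates. Always $T(p,q)\le M(\|q-p\|_1+d)$. The function $\mu$ is a norm, $\E T(0,w)\ge\mu(w)$ for $w\in\Z^d$, and $T(0,w)-\mu(w)=o(\|w\|_1)$ in probability \cite{Ke}. We put $\Lambda_r=[-r,r]^d$.

To break ties, each edge receives an independent label, uniform in $(0,1)$. The \emph{cost} of a path is the pair (passage time, sum of labels), ordered lexicographically. The \emph{geodesic} between two vertices of a subgraph is the almost surely unique path of least cost. Two geodesics of the same subgraph that meet do so along a single subpath.

\subsection{Classical tools}

Kesten's estimate \cite[Proposition 5.8]{Ke} states that
\begin{equation}\label{kesten}
\P(\text{some path from $0$ with $r$ edges has time at most }cr)\le Ce^{-cr}.
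\end{equation}
It holds uniformly for $s$ near $s_0$, because these laws dominate a common law whose atom at $0$ is subcritical. Hence the length of the geodesic from $0$ to $w$ has an exponential tail beyond $C\|w\|_1$. We can also fix $L\ge2$ such that, with probability at least $1-Ce^{-cr}$,
\begin{equation}\label{exit}
\text{every path from $\Lambda_r$ to the outside of $\Lambda_{Lr}$ has time larger than }10dMr.
\end{equation}

For independent Bernoulli variables of mean $\eps$ on $\Z^d$, the expected maximal sum over a connected set of $n$ sites containing $0$ is at most $Cn\eps^{1/d}$ \cite{Ma}. Let $\mathcal A$ be an event determined in $\Lambda_r$ and $\gamma$ the geodesic from $0$ to $w$. Splitting $\Z^d$ into $Cr^d$ classes gives, uniformly for $s$ near $s_0$,
\begin{equation}\label{animal}
\E\,\#\{v\in\gamma:\mathcal A\text{ occurs at }v\}\le C\|w\|_1r^d\,\P(\mathcal A)^{1/d}+C.
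\end{equation}

We use the Harris and BK inequalities \cite{Gr}. We also use Daykin's inequality $|A||B|\le|A\vee B||A\wedge B|$ for finite subsets of a distributive lattice \cite{AD}.

Finally, we need the one-edge case of Jacquet's pattern theorem \cite{Ja}. Let $G$ be bounded and useful, and let $G(A)>0$. Then, with probability at least $1-Ce^{-c\|w\|_1}$, every time-minimizing path from $0$ to $w$ has at least $c\|w\|_1$ edges with $t_e\in A$. For Theorem \ref{thm:cheeger}, where $t_e\in\{0,1\}$ and $A=\{1\}$, this already follows from \eqref{kesten}.

\subsection{Switches}

By \eqref{hyp} there is a nonzero measure $\rho$ with $\rho+\rho(\cdot-\delta)\le G_s$ for all $s$ near $s_0$. We may therefore generate the weights as follows. With probability $2\rho(\R)$ an edge is a \emph{switch}, and its weight is $u+\delta\xi$, where $u$ has law $\rho/\rho(\R)$ and $\xi$ is an independent fair bit. Otherwise its weight is drawn from the remaining part of the law. A switch with $\xi=1$ is called \emph{high}.

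\begin{lemma}\label{lem:high}
There is $\alpha>0$ such that, with probability at least $1-Ce^{-cr}$, every geodesic of $\Lambda_{Lr}$ starting from $0$ and having $r$ edges contains at least $\alpha r$ high edges.
\end{lemma}

\begin{proof}
On \eqref{exit} such a path is a geodesic of $\Z^d$. By \eqref{kesten} its endpoints are at distance at least $cr$. Choose $A$ with $G(A)>0$ on which the conditional probability of being high, given the weight, is bounded below. Jacquet's theorem gives $cr$ edges with weight in $A$. Given weights and labels, these edges are high independently. Sum over the endpoints.
\end{proof}

\section{Resampling along a geodesic}\label{sec:resampling}

\subsection{Interval systems}

Let $V$ be an interval of $n$ integers. An \emph{interval system} is a finite family of constraints $\sum_{i\in I}\xi_i\le b_I$ on $\xi\in\{0,1\}^V$, where the $I$ are possibly empty subintervals and $b_I\in\Z$. Let $\K$ be its set of solutions, and $f(k)$ the number of solutions with $|\xi|:=\sum\xi_i=k$.

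\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item We have $f(k-1)\ge\frac knf(k)$ and $f(k-1)f(k+1)\le f(k)^2$.
\item Let $f(k)>0$ and $0\le m\le k$. Uniform solutions with sums $k-m$ and $k$ can be coupled so that, from the first to the second, every sum over an initial or a final segment increases by an amount in $[0,m]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Changing a $1$ into a $0$ preserves $\K$, which gives the first inequality. Represent solutions by integer heights $(S_0,\dots,S_n)$ with increments $\xi_i$. These form a lattice under coordinatewise maximum and minimum, invariant under adding constants. Daykin's inequality for the sets $\{S_0=0,S_n=k+1\}$ and $\{S_0=1,S_n=k\}$ gives the second inequality.

Take two extendable boundary conditions $\beta\le\beta'$ on $\{0,\dots,i,n\}$. Apply Daykin's inequality to the extensions of $\beta$ with $S_{i+1}\ge h$ and those of $\beta'$ with $S_{i+1}<h$. It shows that $S_{i+1}$ is stochastically larger under $\beta'$. Now sample the two height functions $S,S'$ from left to right, starting at $0$, with common quantiles. Both inequalities in $S\le S'\le S+m$ are preserved at each step.
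\end{proof}

For $q>1$ put
\[
\Theta=\max_{k\ge0}\big(f(k)^{1/q}-f(k-1)^{1/q}\big)\ge0 .
\]
Split $V$ into consecutive nonempty intervals $V_1,V_2,V_3$. Fix a configuration $y$ outside $V_j$ and discard the constraints with $I\supset V_j$. This defines an interval system on $V_j$, with associated quantities $f_{j,y}$ and $\Theta_{j,y}$.

\begin{lemma}\label{lem:step}
For all $\vartheta,\eps\in(0,1)$ there is $q$ such that, for every interval system and every $k\ge\eps n$,
\[
\big(f(k)^{1/q}-f(k-1)^{1/q}\big)_+^q\le\vartheta\sum_{j=1}^3\sum_y\Theta_{j,y}^q .
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails. Divide all counts by $f(k)$, so that $f(k)=1$, and write $f(k-1)=e^{-\lambda}$ with $0<\lambda\le\log(1/\eps)$. Let $A^q$ be the double sum. Then $qA\le\vartheta^{-1/q}\lambda$. Constants in this proof depend only on $\vartheta$ and $\eps$.

\emph{Step 1: mass can be moved between $V_1$ and $V_3$.}
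Let $W(\zeta,u,w)$ count the solutions equal to $\zeta$ on $V_2$, with sums $u$ on $V_1$ and $w$ on $V_3$. Sums below run over $|\zeta|+u+w=k$, with $u,w\in\Z$, so that $\sum W=1$. The constraints containing $V_1$ only truncate $f_{1,y}$ from above. Minkowski's inequality therefore gives
\[
W(\zeta,u,w)^{1/q}-W(\zeta,u-1,w)^{1/q}\le a(\zeta,w),\qquad\text{with }\sum a^q\le A^q .
\]
Put $r=qa/W^{1/q}$. Under the probability $W$ the $q$-th moment of $r$ is at most $\lambda^q/\vartheta$, so the mean of $(r-\lambda)_+$ is at most $\lambda/(\vartheta(q-1))$. Moreover
\[
W(\zeta,u-1,w)\ge W(\zeta,u,w)(1-r/q)_+^q\ge W(\zeta,u,w)\big(e^{-\lambda}-\lambda^2/q-(r-\lambda)_+\big).
\]
Since $\sum W(\zeta,u-1,w)=e^{-\lambda}$, we obtain
\[
\sum|W(\zeta,u-1,w)-e^{-\lambda}W(\zeta,u,w)|\le C\lambda/q .
\]
The same holds with $w$ decreased instead of $u$. Hence
\[
\sum|W(\zeta,u+1,w-1)-W(\zeta,u,w)|\le C_1\lambda/q .
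\]
For $m=\lfloor q/(C_1\lambda)\rfloor$ this yields
\begin{equation}\label{overlap}
\sum\sqrt{W(\zeta,u,w)\,W(\zeta,u+m,w-m)}\ge1/2 .
\end{equation}

\emph{Step 2: exchange.}
Define $\widetilde W$ like $W$, but replace every constraint with $I\supset V_2$ by $\sum_{i\notin I}\xi_i\ge k-b_I$. The new conditions do not involve $V_2$, and they are equivalent to the old ones when $|\xi|=k$. Let $F(k')$ be the total of $\widetilde W$ over $|\zeta|+u+w=k'$. Then $F(k)=1$, and Minkowski's inequality gives $F(k+m)\le(1+mA)^q$.

Fix $\zeta$. The constraints not containing $V_2$ split into a system on $V_1$ and a system on $V_3$, with counts $f_1$ and $f_3$. Take independent uniform solutions with sums $u$ and $w$. Let $P(u,w,h)$ be the probability that $\sum_{i\notin I}\xi_i\ge h-b_I$ for all $I\supset V_2$. Thus
\[
W=f_1(u)f_3(w)P(u,w,|\zeta|+u+w),\qquad\widetilde W=f_1(u)f_3(w)P(u,w,k).
\]
Lemma \ref{lem:lattice}(2) on $V_1$ gives
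\[
P(u+m,w,k)\ge P(u,w,k),\qquad P(u,w-m,k-m)\ge P(u+m,w-m,k).
\]
Consequently
\[
\widetilde W(\zeta,u+m,w)\,W(\zeta,u,w-m)\ge W(\zeta,u,w)\,W(\zeta,u+m,w-m).
\]
By \eqref{overlap} and the Cauchy--Schwarz inequality, $F(k+m)f(k-m)\ge1/4$. Log-concavity gives $f(k-m)\le e^{-\lambda m}$. For large $q$, the number $g=\lambda m/q$ lies in $[1/(2C_1),1/C_1]$, and we have shown that
\[
\big((1+\vartheta^{-1/q}g)e^{-g}\big)^q\ge1/4 .
\]
This is false for large $q$, because $(1+g)e^{-g}$ is bounded away from $1$.
\end{proof}

Fix $n_0\ge1$ and $\eps\in(0,1)$. Let $\K^\circ$ be the set of $\xi$ for which there is an interval $V'$, with $|V'|\ge n_0$, such that all constraints with $I\not\supset V'$ hold. Let $\K^\flat$ be the set of $\xi\in\K^\circ$ that have density less than $\eps$ on some interval of length at least $n_0$.

\begin{prop}\label{prop:system}
For every $A>0$ there is $q=q(A,\eps)$ such that, for all $n\ge n_0$,
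\[
\Theta^q\le(6n_0/n)^A|\K^\circ|+|\K^\flat| .
\]
\end{prop}

\begin{proof}
Take $q$ from Lemma \ref{lem:step} with $\vartheta=4^{-A}/3$, and use induction on $n$. If $n<6n_0$, then $\Theta^q\le|\K|\le|\K^\circ|$. If the maximum defining $\Theta$ is attained at some $k<\eps n$, then $\Theta^q\le|\K^\flat|$. Otherwise choose all $|V_j|\ge n/4$ and apply the lemma. For each $j$ we have $\sum_y|\K_{j,y}^\circ|\le|\K^\circ|$ and $\sum_y|\K_{j,y}^\flat|\le|\K^\flat|$, which closes the induction.
\end{proof}

\subsection{Anti-concentration}

Let $\pi=(\pi_0,\dots,\pi_r)$ start from $0$. Reveal everything except the bits of the switches of $\pi$. A \emph{bypass} is a path joining two vertices of $\pi$ and having nothing else in common with $\pi$. It is \emph{harmless} if it costs more than the piece of $\pi$ with the same endpoints.

If all bypasses contained in a set $B$ are harmless, then every subpath of $\pi$ contained in $B$ is a geodesic of $B$. Indeed, replacing the bypasses of a competitor by pieces of $\pi$ gives a cheaper walk on $\pi$.

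Harmlessness is an interval constraint on the bits. So the condition that $\pi$ is a geodesic of $\Lambda_{Lr}$ is an interval system $\K_\pi$, with counts $f_\pi$. Let $X_\pi$ be the number of high edges of $\pi$. Given $\chi_0>0$, call $\pi$ \emph{good} if both of the following hold:
\begin{itemize}
\item $f_\pi(X_\pi-k)\ge f_\pi(X_\pi)/2$ for $0\le k\le r^{\chi_0}$;
\item every path from $\pi$ to the outside of $\Lambda_{Lr}$ using no edge of $\pi$ has time larger than $Mr$.
\end{itemize}

\begin{lemma}\label{lem:good}
For every $A$ there is $\chi_0>0$ such that, for large $r$, with probability at least $1-r^{-A}$, all geodesics of $\Lambda_{Lr}$ starting from $0$ and having $r$ edges are good.
\end{lemma}

\begin{proof}
By \eqref{kesten}, \eqref{exit} and Lemma \ref{lem:high}, outside an event of superpolynomially small probability, all these geodesics satisfy the second condition, have at least $\alpha r$ switches, and obey
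\begin{equation}\label{bilip}
\|\pi_i-\pi_j\|_1\ge c|i-j|\qquad\text{whenever }|i-j|\ge\sqrt r .
\end{equation}
We consider only paths with the last two properties. Put $n_0=3\lceil\sqrt r\,\rceil$ and $\eps=\alpha/2$.

We claim that, in any environment, at most $r^C$ such paths have their actual bits in $\K_\pi^\circ$. For such a path choose an index $m$ with at least $\sqrt r$ switches of $V'$ on each side. For $i\le m$ take a dyadic cube containing $\pi_i$, whose diameter is a small fixed multiple of $\max(m-i,\sqrt r)$, up to a factor $2$. Let $B$ be the union of these cubes, intersected with $\Lambda_{Lr}$.

By \eqref{bilip}, $B$ contains no $\pi_j$ with $j\ge m+\sqrt r$. So all bypasses in $B$ are harmless, and $(\pi_0,\dots,\pi_m)$ is the geodesic of $B$ between its endpoints. Given $\pi_m$, there are boundedly many possible cubes of each size, and there are $O(\log r)$ sizes. Thus there are at most $r^C$ choices for $B$. The same applies to the other half of $\pi$, and the claim follows.

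Similarly, let the bits be in $\K_\pi^\circ$, and let $r'$ be a small multiple of $\sqrt r$. By \eqref{bilip}, every subpath with $r'$ edges is a geodesic of the box of radius $Lr'$ around its starting point. By Lemma \ref{lem:high}, the event that some $\pi$ has its bits in $\K_\pi^\flat$ therefore has superpolynomially small probability.

Let $n_\pi$ be the number of switches of $\pi$. The bits are uniform, so $\E\sum_\pi2^{-n_\pi}|\K_\pi^\circ|$ is the expected number of paths with bits in $\K_\pi^\circ$, and likewise for $\K_\pi^\flat$. For any $A'$, Proposition \ref{prop:system} thus provides $q$ such that $\E\sum_\pi2^{-n_\pi}\Theta_\pi^q\le r^{-2A'}$ for large $r$. The expected number of geodesics with $f_\pi(X_\pi)<r^{A'}\Theta_\pi^q$ is then at most $(r+1)r^{-A'}$. For all other geodesics,
\[
f_\pi(X_\pi-k)^{1/q}\ge f_\pi(X_\pi)^{1/q}\big(1-kr^{-A'/q}\big).
\]
Take $A'=A+2$ and $\chi_0<A'/q$.
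\end{proof}

Let $\gamma$ be the geodesic from $0$ to $w$. Call an index $k$ \emph{$(K,r)$-avoidable} if some path from $0$ to $w$, of time at most $T(0,w)+K$, uses none of the $r$ edges following $\gamma_k$.

\begin{prop}\label{prop:anti}
\begin{enumerate}
\item There is $\chi\in(0,1/2)$ such that, for large $w$,
\[
\P\big(|T(0,w)-\mu(w)|\le\|w\|_1^{2\chi}\big)\le1/2 .
\]
\item For every $K$, with expectation taken under $G_s$,
\[
\lim_{r\to\infty}\ \limsup_{s\to s_0,\ w\to\infty}\ \|w\|_1^{-1}\,\E\,\#\{(K,r)\text{-avoidable indices}\}=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Condition on the path $\gamma$ and on everything except the bits of a subpath $\pi$ with $r$ edges. These bits are then uniform on a set $\K'\subset\K_\pi$. Suppose that the second condition of goodness holds. Then $\K'$ is obtained from $\K_\pi$ by adding constraints on initial and final segments only. By Lemma \ref{lem:lattice}(2), the proportion of solutions with sum $k$ that lie in $\K'$ is nonincreasing in $k$.

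It follows that each value of $X_\pi$ making $\pi$ good has conditional probability at most $2r^{-\chi_0}$. Also $T(0,w)-\delta X_\pi$ is fixed by the conditioning. So, for any $\tau$ fixed by the conditioning,
\[
\P\big(\pi\text{ is good},\ |T(0,w)-\tau|\le K\,\big|\,\cdot\,\big)\le C(K+1)r^{-\chi_0}.
\]
For (1), take the first $\|w\|_1$ edges and $\tau=\mu(w)$. For (2), let $\tau$ be the least time of a path avoiding the edges of $\pi$. The subpaths that are not good are counted by \eqref{animal} and Lemma \ref{lem:good} with $A>d^2$. That lemma concerns a local event, whose probability is continuous in $s$.
\end{proof}

\section{Lower deviations}\label{sec:lower}

\begin{prop}\label{prop:lower}
For $z\in\Z^d$, $T=T(0,z)$ and $0\le u\le c$,
\[
\log\E e^{u(\E T-T)}\ge cu^2(\Var T-C).
\]
\end{prop}

\begin{proof}
Run Dijkstra's algorithm from $0$. Vertices are processed in increasing order of cost, and processing $v$ reveals its unrevealed incident edges. Let $\F_v$ and $\F_v^+$ be the information just before and just after this step. Let $\gamma$ be the geodesic to $z$. Its vertices are processed in order, and the edge by which it leaves $v$ is revealed with $v$. Put
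\[
a_v=\P(v\in\gamma\mid\F_v),\qquad h_v=\P(\gamma\text{ leaves $v$ by a high edge}\mid\F_v),
\]
and $V=\sum_v\E a_v^2\le\E|\gamma|+1$, $V'=\sum_v\E h_v^2$.

\emph{Step 1: $\Var T\le CV$.}
Resampling the edges revealed with $v$ increases $T$ by at most $2M\mathbf 1_{v\in\gamma}$. The corresponding martingale increment of $T$ thus has second moment at most $4M^2\E[\P(v\in\gamma\mid\F_v^+)^2]$, and it vanishes for $v=z$. If $v\ne z$ lies on $\gamma$, so does a neighbour $w$ processed later. By Jensen's inequality, the last expectation is at most $2d\sum_{w\sim v}\E a_w^2$.

\emph{Step 2: $V\le CV'+C$.}
Let $\mathcal A_{v,w}\in\F_w$ be the event that the last $R$ edges of the geodesic from $0$ to $w$ start at $v$ and that none of them is high. We claim that $\P(\mathcal A_{v,w}\mid\F_v)\le Ce^{-cR}$.

These $R$ edges are unrevealed at $\F_v$. By \eqref{kesten} we may assume that the first half of them takes time at least $cR$. The vertex then reached is at distance at least $cR/M$ from all processed vertices, since weights are at most $M$. A box of radius $c'R$ around it is therefore unrevealed. Lemma \ref{lem:high} in this box, and a union bound over its centre, prove the claim.

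If $v\in\gamma$, then $z$ is within $R$ steps of $v$, or one of the next $R$ edges is high, or some $\mathcal A_{v,w}$ occurs with $w\in\gamma$. Hence
\[
a_v\le\mathbf 1_{\|v-z\|_1\le R}+\sum_{\|w-v\|_1\le R}\E\big[h_w\mathbf 1_{w\text{ not before }v}+a_w\mathbf 1_{\mathcal A_{v,w}}\,\big|\,\F_v\big].
\]
By the Cauchy--Schwarz inequality, $V\le CR^d+CR^{2d}V'+CR^{2d}e^{-cR}V$. Fix $R$ large.

\emph{Step 3: change of measure.}
Let $\lambda\le1/2$. Each high edge revealed with $v$ is turned low with probability $\lambda h_v$, using independent coins. The exploration is still driven by the original weights. The new passage time $T^-$ is at most the new time of $\gamma$, so $\E T^-\le\E T-\delta\lambda V'$.

Given the past, each new bit has a law of relative entropy at most $\lambda^2h_v^2$ with respect to a fair bit. Let $\mathcal L$ be the product of the likelihood ratios that make these bits fair again. Then $\E\log\mathcal L\ge-2d\lambda^2V'$, and Jensen's inequality gives
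\[
\E e^{u(\E T-T)}=\E\big[\mathcal L\,e^{u(\E T-T^-)}\big]\ge\exp\big(u\delta\lambda V'-2d\lambda^2V'\big).
\]
(One modifies only finitely many steps of the exploration and then passes to the limit.) Take $\lambda=u\delta/(4d)$.
\end{proof}

\section{Choice of a scale}\label{sec:scale}

Fix $x$ with $\mu(x)=1$ and a linear form $\ell\le\mu$ with $\ell(x)=1$. Put $\kappa=\mu-\ell$ and
\[
H(\pi)=T(\pi)-\ell(\Delta\pi),\qquad H(p,q)=T(p,q)-\ell(q-p).
\]
Let $\|\xi\|_\psi=\inf\{a:\E e^{|\xi|/a}\le2\}$. A maximum of $k$ variables has $\psi$-norm at most $C\log(k+1)$ times the largest of their $\psi$-norms. The letter $Y$ denotes a nonnegative variable with $\P(Y>y)\le Ce^{-y}$.

For a small constant $\eta$, fixed in Lemma \ref{lem:paths}, set
\[
\sigma(n)=1+\max_{w\in\Z^d,\ \mu(w)\le n}\big(\|T(0,w)-\mu(w)\|_\psi-\eta\kappa(w)\big)_+ .
\]
Proposition \ref{prop:anti}(1), applied near $nx$, gives $\sigma(n)\ge cn^{2\chi}$.

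\subsection{Frames}

A \emph{frame} is a pair $(z,b)\in\R^d\times(0,\infty)$ with $\mu(z)\ge1$ such that
\[
\kappa(z)\le b\le\mu(z),\qquad\sigma(m)\le\eta b\,(m/\mu(z))^\chi\quad\text{for }1\le m\le\mu(z).
\]
In particular $b\ge\mu(z)^\chi$. To a frame we attach the convex body of linear forms
\[
D=\{\ell'\le\mu:\ell'(z)\ge\mu(z)-b\},
\]
which contains $\ell$. Let $\ell^*$ be its centroid, and define $\kappa^*$ and $H^*$ with $\ell^*$ in place of $\ell$. The unadorned norm is
\[
\|v\|=\frac2b\max_{\ell',\ell''\in D}(\ell'-\ell'')(v).
\]
Clearly $\|z\|\le2$, $\kappa^*(z)\le b$, $|(\ell-\ell^*)(v)|\le b\|v\|/2$ and $\|v\|\le4\mu(v)/b$.

\begin{lemma}\label{lem:frame}
Let $c_1=1/(2d+2)$. For all $v$, and all $u$ with $\|u\|\le1$,
\[
\mu(v)\le\mu(z)\|v\|/2,\qquad\kappa^*(v)\ge c_1b\|v\|,\qquad\kappa^*(z+u)\le3b/2 .
\]
\end{lemma}

\begin{proof}
Let $\ell_0\le\mu$ satisfy $\ell_0(z)=\mu(z)$. With $t=b/(2\mu(z))$, the body $D$ contains $(1-t)\ell_0+t\ell'$ for every $\ell'\le\mu$. This gives the first bound. The centroid of a convex body is at distance at least $1/(d+1)$ of the width from each supporting hyperplane. This gives the second.

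If $\ell'\le\mu$ is not in $D$, the segment from $\ell_0$ to $\ell'$ contains a form $\ell''\in D$ with $(\ell''-\ell_0)(z)=-b$. Then $(\ell''-\ell_0)(z+u)<0$, and so $\ell'(z+u)<\ell_0(z+u)$. Thus $\mu(z+u)$ is attained on $D$, which gives the third bound.
\end{proof}

It follows that $\kappa\le(d+2)\kappa^*$. Hence, for $v=q-p$ with $\mu(v)\le\mu(z)$,
\begin{equation}\label{dev}
\|T(p,q)-\mu(v)\|_\psi\le C\eta\Big(b\Big(\frac{\mu(v)\vee1}{\mu(z)}\Big)^\chi+\kappa^*(v)\Big).
\end{equation}
In the next three lemmas, this is the only estimate on the law that is used. For a fixed frame it also holds under $G_s$ for $s$ near $s_0$, with $2C$ in place of $C$. Indeed it involves finitely many bounded variables whose laws are continuous in $s$.

\begin{lemma}\label{lem:chain}
For $1/\mu(z)\le\theta\le1/3$ and $p_0\in\R^d$, the suprema over $\|p-p_0\|\le\theta$ of $H^*(p,p_0+4\theta z)_+$ and of $H^*(p_0-4\theta z,p)_+$ have $\psi$-norm at most $C\theta^\chi b$.
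\end{lemma}

\begin{proof}
Let $\theta_k=2^{-k}\theta$. Approximate $p$ by points $p_k$ in $\theta_k$-nets of the ball, starting from $p_0$, and put $q_k=p_k+4\theta_kz$. Then $q_k-q_{k+1}=2\theta_k(z+u)$ with $\|u\|\le1$. There are at most $C^{k+1}$ possible pairs $(q_{k+1},q_k)$. By Lemma \ref{lem:frame} and \eqref{dev}, each satisfies $\|H^*(q_{k+1},q_k)\|_\psi\le C\theta_k^\chi b$. Stop when $\theta_k\mu(z)\le1$, at which point $q_k$ is within bounded Euclidean distance of $p$. The sum of the maxima has $\psi$-norm at most $C\sum_k(k+1)\theta_k^\chi b$. The second supremum is treated symmetrically.
\end{proof}

Let $\theta\le10^{-3}$. A maximal $\theta$-separated set partitions $\R^d$ into \emph{cells} of radius at most $\theta$. Two cells are \emph{close} if they contain points at distance at most $1/2$.

\begin{lemma}\label{lem:union}
Suppose that numbers $F(Q,Q')$ are attached to the pairs of close cells, and that
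\[
\Big\|\sup_{p\in Q,\,p'\in Q'}\big(F(Q,Q')-H^*(p,p')\big)_+\Big\|_\psi\le\eps b .
\]
Then there is $Y$ such that the following holds. For every path starting in the unit ball and cut into $\nu$ consecutive pieces $\pi^i$ with $\|\Delta\pi^i\|\le1/2$,
\[
\sum_i\big(F_i-H^*(\pi^i)\big)_+\le C\eps b\,\big(\nu\log(1/\theta)+Y\big),
\]
where $F_i$ is attached to the end cells of $\pi^i$.
\end{lemma}

\begin{proof}
Fix the sequence of cells and integers $k_i\ge0$. By the BK inequality, the probability that there are edge-disjoint pieces with errors at least $k_i\eps b$ is at most $\prod_i2e^{-k_i}$. There are at most $(C/\theta)^{d(\nu+1)}$ sequences of cells. Sum over these, over the $(k_i)$ with $\sum k_i\ge C\nu\log(1/\theta)+2y$, and over $\nu$.
\end{proof}

\begin{lemma}\label{lem:paths}
If $\eta$ is small enough, then for every frame with $b$ large there is $Y$ such that every path $\pi$ starting in the unit ball has the following properties.
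\begin{enumerate}
\item $H^*(\pi)\ge cb\operatorname{diam}_{\|\cdot\|}(\pi)-Cb(1+Y)$.
\item Any $k$ edge-disjoint subpaths $\pi^1,\dots,\pi^k$ satisfy
\[
\sum_iH(\pi^i)\le CH(\pi)_++Cb\,(1+k+\|\Delta\pi\|+Y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For close cells with centres $p_0,p_0'$ put $w=p_0'-p_0+8\theta z$, so that $\|w\|\le2/3$. Put $p_-=p_0-4\theta z$. For $p,p'$ in these cells, the triangle inequality and Lemma \ref{lem:chain} show that $H^*(p,p')\ge H^*(p_-,p_-+w)$, up to an error of $\psi$-norm $C\theta^\chi b$ that is uniform in $p,p'$.

Let $t\ge0$ be minimal with $\kappa^*(w+tz)\le2b$. By Lemma \ref{lem:frame}, $t\le2/3$ and $\mu(w+tz)\le\mu(z)$. We have
\begin{equation}\label{extend}
H^*(p_-,p_-+w)\ge H^*(p_-,p_-+w+tz)-H^*(p_-+w,p_-+w+tz).
\end{equation}
By \eqref{dev}, the right side equals $\kappa^*(w+tz)-t\kappa^*(z)$ up to an error of $\psi$-norm $C\eta b$. This number is at least $c_1b\|w\|$ if $t=0$, and at least $4b/3$ if $t>0$. So Lemma \ref{lem:union} applies with $F=c_1b\|w\|$ and $\eps=C(\theta^\chi+\eta)$. Choose $\theta$, and then $\eta$, so that its error per piece is at most $c_1b/12$.

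Cut $\pi$ each time it has moved by $1/5$ from the previous cut. Lattice steps have small norm, so the $\nu$ pieces have diameter at most $1/2$. All but the last have $F\ge c_1b/6$. Therefore $cb\nu\le H^*(\pi)+Cb(1+Y)$, which gives (1).

For (2), add the $2k$ endpoints of the $\pi^i$ to the cuts. By Lemma \ref{lem:union}, the pieces outside the $\pi^i$ have total $H$ at least $-Cb(\nu+k+Y)$. Subtract this from $H(\pi)$ and use the bound on $\nu$.
\end{proof}

\begin{lemma}\label{lem:ui}
For every $\lambda>0$, $\E\exp(\lambda|T(0,z)-\mu(z)|/b)$ is bounded uniformly over all frames.
\end{lemma}

\begin{proof}
We may assume that $b$ and $\mu(z)/b$ are large, since otherwise the variable is bounded. For a small fixed $\theta$, the pair $(\theta z,\theta^\chi b)$ is then a frame. Lemma \ref{lem:paths}(1) in that frame gives $\mu(z)-T(0,z)\le C_\theta b+C\theta^\chi bY$. This controls the lower tail if $\theta$ is small in terms of $\lambda$.

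For the upper tail, divide $[0,z]$ into $k$ equal parts. Let $T_i$ be the time across the $i$-th part, restricted to a box of radius $C\mu(z)/k$. These variables have a range of dependence bounded independently of $k$, and they are at most $C\mu(z)/k$. By \eqref{exit}, each equals the unrestricted time except with probability $Ce^{-c\mu(z)/k}$. By \eqref{dev}, the unrestricted time differs from $\mu(z)/k$ by a variable of $\psi$-norm at most $Ck^{-\chi}b$. Choose $k$ large in terms of $\lambda$, and apply H\"older's inequality over the boundedly many independent classes.
\end{proof}

\subsection{Frames with large fluctuations}

\begin{lemma}\label{lem:variance}
There are frames $(z_j,b_j)$ with $z_j\in\Z^d$, $b_j\to\infty$, $b_j=o(\mu(z_j))$ and $\Var T(0,z_j)\ge cb_j^2$.
\end{lemma}

\begin{proof}
Since $\sigma(n)/n^\chi\to\infty$, there are arbitrarily large $n$ at which this ratio is maximal over $[1,n]$. We work along these $n$. Let $z$ attain the maximum defining $\sigma(n)$, and put $b=(\sigma(n)+\kappa(z))/\eta$. Then
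\begin{equation}\label{large}
\|T(0,z)-\mu(z)\|_\psi\ge cb .
\end{equation}
The left side is $o(\mu(z))$, so $(z,b)$ is a frame.

Suppose that, along a subsequence, some $w\in\Z^d$ with $\mu(w)\le\mu(z)$ and $\kappa^*(w)\le3b$ has $\Var T(0,w)\ge cb^2$. This variance is $o(\mu(w)^2)$, so the pairs $(w,3(d+2)b)$ are the required frames.

Otherwise all these variances are $o(b^2)$, uniformly. Apply Lemma \ref{lem:ui} to $(w,3(d+2)b)$; if this pair is not a frame, then $T(0,w)\le Cb$. We get
\begin{equation}\label{small}
\|T(0,w)-\E T(0,w)\|_\psi=o(b)\quad\text{uniformly over these }w .
\end{equation}
We show that $\E T(0,z)-\mu(z)=o(b)$, which contradicts \eqref{large}.

Fix a small $\rho>0$, and $\theta\le\rho^2$ with $\theta^\chi\log(1/\theta)\le\rho^3$. Define $w$ for close cells as in the proof of Lemma \ref{lem:paths}. Call the pair \emph{ordinary} if $\kappa^*(w)\le2b$. Put $F=\E H^*(0,w)$ for ordinary pairs and $F=b$ for the others. For the latter, the right side of \eqref{extend} has mean at least $b$. By \eqref{small}, Lemma \ref{lem:union} thus applies with $\eps=C\theta^\chi$ when $n$ is large.

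Cut the geodesic from $0$ to $Nz$ each time it has moved by $\rho$. All of the $\nu$ pieces but the last have $F_i\ge c\rho b$. As $N\to\infty$, with probability tending to one,
\[
\sum_iF_i\le N\kappa^*(z)+C\rho^3b\nu+o(N).
\]
Hence $\nu\le CN/\rho$ and $\sum F_i\le N(\kappa^*(z)+C\rho b)$. At most $CN$ pieces are not ordinary. Summing over the ordinary pieces other than the last, we obtain
\[
\frac1N\sum w_i=z+u\quad\text{with }\|u\|\le C\rho,\qquad\frac1N\sum F_i\le\kappa^*(z)+C\rho b .
\]
By Carath\'eodory's theorem, the vector $N^{-1}\sum(w_i,F_i)$ is a combination of at most $d+1$ of the $(w_i,F_i)$, with coefficients $0\le\alpha_i\le C/\rho$. If $t$ is a large enough multiple of $\rho$, then
\[
z=\sum\lfloor(1-t)\alpha_i\rfloor w_i+t(z+u')\quad\text{with }\|u'\|\le1 .
\]
Subadditivity and \eqref{dev} give $\E H^*(0,z)\le\kappa^*(z)+C\rho^\chi b+C/\rho$. Since $\rho$ is arbitrary, the claim follows.
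\end{proof}

Pass to a subsequence along which the limits
\[
\mathsf p(J,a)=\lim_j\P\big(H(0,Jz_j)\le-aJb_j\big)
\]
exist for all integers $J,a\ge1$. Put $I(a)=\inf_J\big(-J^{-1}\log\mathsf p(J,a)\big)$.

\begin{prop}\label{prop:rate}
The function $I$ is finite and nondecreasing. For every integer $C'\ge1$ there are arbitrarily large $a$ with
\begin{equation}\label{choice}
I(a-C')+I(\lfloor a/3\rfloor-C')>I(a)+2 .
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:lower} and Lemmas \ref{lem:ui} and \ref{lem:variance}, any limit $\xi$ in law of $-H(0,z_j)/b_j$ satisfies $\E e^{\lambda\xi}\ge e^{c\lambda^2-C\lambda}$ for all $\lambda>0$. Hence $\P(\xi>a)\ge e^{-Ca^2}$, and so $I(a)\le Ca^2$, for infinitely many $a$. Lemma \ref{lem:paths}(1) gives $I(a)\ge ca-C$.

If \eqref{choice} failed for all large $a$, we would have $I(a)-I(a-C')\ge I(\lfloor a/4\rfloor)/2$. Summation would give $I(a)\ge ca\,I(\lfloor a/9\rfloor)$, and then $I(a)\ge ca^3$, a contradiction.
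\end{proof}

\section{Averages along long geodesics}\label{sec:averages}

Consider numbers $N_i\to\infty$ and random pairs $(s_i,\zeta_i)\in U\times\Z^d$. Given the pair, the weights have law $G_{s_i}$, and $\gamma$ is the geodesic from $0$ to $\zeta_i$. We often drop the index $i$. The sequence is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $s_i\to s_0$ and $\zeta_i/N_i\to x$ uniformly, and $\E|T(0,\zeta_i)-N_i|=o(N_i)$;
\item[(A2)] for each $Z\in\Z^d$, the total variation distance between $(s_i,\zeta_i+Z)$ and $(s_i,\zeta_i)$ tends to $0$;
\item[(A3)] for each $Z\in\Z^d$, $\E[T(0,\zeta_i+Z)-T(0,\zeta_i)]\to\ell(Z)$, where $\ell\le\mu$ is a linear form with $\ell(x)=1$.
\end{itemize}
We use Section \ref{sec:scale} with this $\ell$. The \emph{level} of a vertex is its image under $\ell$, and the level of an edge is that of its midpoint. One step changes the level by at most $M$.

A \emph{local statistic} $\phi_k$ is a bounded translation-invariant function of the $k$-th edge of $\gamma$, of a bounded number of neighbouring edges of $\gamma$, and of the weights within bounded distance. We require it to be unchanged when $\gamma$ is reversed. Let $\bar\phi(k,m)$ be the average of $\phi_{k-m+1},\dots,\phi_k$.

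Along a subsequence, the finite measures
\[
N^{-1}\,\E\sum_k\delta_{(\phi_{k+l})_{l\in\Z}}
\]
converge weakly to a shift-invariant measure $\Q$; the values near the ends of $\gamma$ play no role. By the ergodic theorem, $\bar\phi(0,m)$ converges $\Q$-almost everywhere to a limit $\tau$.

\begin{prop}\label{prop:unique}
The limit $\tau$ is constant $\Q$-almost everywhere.
\end{prop}

In this section $(z,b)=(z_j,b_j)$, $n=\mu(z)$ and $m=\lfloor n/(4M)\rfloor$. Statements hold for $j$ large and then $i$ large. Constants do not depend on $j$ or $i$.

\subsection{Backtracking}

Given $c_2>0$, an index $k$ is \emph{ballistic} if $\ell(\gamma_k)-\ell(\gamma_{k-l})\ge c_2l$ for all $m\le l\le k$.

Let $t$ be independent and uniform on $[\eps_iN,(1-\eps_i)N]$, where $\eps_i\to0$ slowly. The \emph{layer} is the set of vertices with level in $[t-M,t+M]$. Two visits of $\gamma$ to the layer belong to the same \emph{run} if $\gamma$ stays at levels in $(t-n,t+n)$ between them. Let $r_t$ be the number of runs and $\lambda_t$ their total length. Let $k(t)$ be the index of the first visit. Each positive index equals $k(t)$ for a set of $t$ of measure at most $M$.

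\begin{lemma}\label{lem:back}
For a suitable $c_2$, the expected number of non-ballistic indices and the expectation of $\max_\gamma\ell-\ell(\zeta)$ are at most $CbN/n$. Moreover
\[
\E[\lambda_t+n(r_t-1)]\le Cb .
\]
\end{lemma}

\begin{proof}
The pair $(nx,b)$ is a frame, in which $\|\zeta\|\le3N/n$. Apply Lemma \ref{lem:paths}(2) to $\gamma$ in this frame, and note that $\E H(\gamma)_+=o(N)$ by (A1).

Call a vertex \emph{slow} if some path from it with $\lceil b\rceil$ edges has time at most $c\lceil b\rceil$. By \eqref{kesten}, \eqref{animal} and $b\ge n^\chi$, the expected number of slow vertices on $\gamma$ is at most $N/n$. A subpath $\pi$ has time at least $c|\pi|-Cb(1+\#\{\text{slow vertices of }\pi\})$. We conclude that there are $c_2>0$ and a variable $\Xi$ with $\E\Xi\le CbN/n$ such that any $k$ edge-disjoint subpaths satisfy
\begin{equation}\label{family}
\sum_{l\le k}\big(2c_2|\pi^l|-\ell(\Delta\pi^l)\big)\le Cbk+\Xi .
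\end{equation}

Taking the subpath after the highest vertex bounds $\max_\gamma\ell-\ell(\zeta)$. The non-ballistic indices are covered by subpaths with $|\pi|\ge m$ and $\ell(\Delta\pi)<c_2|\pi|$. By Vitali's lemma, a disjoint subfamily has at least a third of the size of their union. Since $b=o(m)$, \eqref{family} bounds this size by $C\Xi$.

Now let $t$ range over an arithmetic progression of step $3n$. Between two runs, $\gamma$ descends by at least $n-M$ while staying within $n+M$ of level $t$. Applying \eqref{family} to these descents gives $\sum_tn(r_t-1)\le C\Xi$. Applying it to the runs gives $\sum_t\lambda_t\le CbN/n+C\Xi$. Average over the offset of the progression.
\end{proof}

\subsection{A slab containing a gain}

For integers $K,J\ge1$ put $Z=(J+2K+10)z$ and
\[
\cT=\{p:\|p-uz\|\le K\text{ for some }u\in[K+5,K+5+J]\}.
\]
The tube $\cT$ has levels in $[3n,\ell(Z)-3n]$. Let $S$ be the set of edges with level in $[M,\ell(Z)-M]$. Let $T^S\ge T$ be the passage time obtained by giving weight $M$ to all edges outside $S$. Put
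\[
\Gamma_S=\sup_{p\in\cT}\big(T^S(0,p)-\ell(p)\big)_++\sup_{p\in\cT}\big(T^S(p,Z)-\ell(Z-p)\big)_+ .
\]

\begin{lemma}\label{lem:connect}
If $J$ is large in terms of $K$, then $\E\Gamma_S\le CJb$, with $C$ independent of $K$ and $J$. The same holds under $G_s$ for $s$ near $s_0$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the first supremum. Cover $\cT$ by $CJK^d$ balls of radius $1/8$. If $p_0$ is the centre of one of them, then $p_0-z/2=kz+u(z+u')$, with $k$ a nonnegative integer, $u\le K+3$ and $\|u'\|\le1$. Go from $0$ to $kz$ in steps $z$, then to $p_0-z/2$ in $O(K)$ equal steps, and finish with Lemma \ref{lem:chain}. By \eqref{dev},
\[
\Big\|\sup_{p\in\cT}H(0,p)_+\Big\|_\psi\le CJb+CKb\log(JK)\le CJb .
\]
By Lemma \ref{lem:paths}(2), there is $\Xi$ with $\|\Xi\|_\psi\le CJb$ such that all subpaths of the geodesics from $0$ to $\cT$ have $H\le\Xi$.

If $\Xi<n$, these geodesics stay below level $\ell(Z)-2n$. On such a geodesic, the last vertex $v$ with level at most $2M$ has $T(0,v)\le\Xi+2M$. By \eqref{kesten}, $\|v\|_1\le C(\Xi+1+Y)$. Replacing the initial part by a lattice-shortest path to $v$ gives the bound. The event $\Xi\ge n$ contributes at most $CJn\,e^{-cn/(Jb)}=o(b)$. Finally, $\Gamma_S$ is bounded and its law is continuous in $s$.
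\end{proof}

\begin{lemma}\label{lem:plant}
Let $C_1$ and $\eps_1>0$ be given. There are $a>C_1$, $K$ and arbitrarily large $J$ such that, for all large $j$, there is a decreasing event $\cP$, determined by the weights in $\cT$, with the following properties.
\begin{enumerate}
\item $\P(\cP)\ge e^{-J(I(a)+1)}$, and on $\cP$ some path in $\cT$ from $(K+5)z$ to $(K+5+J)z$ has $H\le-aJb$.
\item Given $\cP$, the following holds with probability at least $1-\eps_1$. Let $P^1,P^2$ be paths with endpoints in $\cT$ and with $H\le-(a-C_1)Jb$, whose intersection is empty or a common subpath. Then they share at least $4m$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a large $a$ satisfying \eqref{choice}, where $C'$ is a large constant depending only on $C_1$ and on the constant of Lemma \ref{lem:connect}. Choose $J_0$ with $\mathsf p(J_0,a)>e^{-J_0(I(a)+1)}$. By Lemma \ref{lem:paths}(1) we can choose $K$ so that, with probability at least $e^{-J_0(I(a)+1)}$, some path from $0$ to $J_0z$ inside the ball of radius $K$ has $H\le-aJ_0b$.

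Let $J$ be a multiple of $J_0$. Let $\cP$ be the intersection of the $J/J_0$ consecutive translates of this event along the tube. Harris's inequality gives (1).

Let $\mathcal E(u)$ be the event that some path with endpoints in $\cT$ has $H\le-uJb$. By Lemma \ref{lem:connect}, the decreasing event $\{\Gamma_S\le CJb\}$ has probability at least $1/2$. Together with $\mathcal E(u)$, it implies $H(0,Z)\le-(u-C)Jb$. By Harris's inequality and the definition of $I$, for $J$ large,
\[
\P(\mathcal E(a-C_1))\le3e^{-JI(a-C')},\qquad\P(\mathcal E(a/3))\le3e^{-JI(\lfloor a/3\rfloor-C')}.
\]
By the BK inequality and \eqref{choice}, these two events occur disjointly with probability at most $9e^{-J}$ given $\cP$.

Next fix a range of levels of length $2n$. Let $\mathcal A$ be the event that some path starting in $\cT$ has $H^*\le-Jb$ and uses edges of $\cT$ only in this range. By Lemma \ref{lem:paths}(1), $\P(\mathcal A)\le CJK^de^{-cJ}$. The event $\mathcal A$ is independent of the intersection of all but $O(K)$ of the events defining $\cP$. By Harris's inequality, $\P(\mathcal A\mid\cP)\le C(a,J_0,K)\,Je^{-cJ}$. For $J$ large we can therefore exclude the disjoint occurrence above, and also $\mathcal A$ for $CJ$ ranges such that every range of length $n$ meeting $\cT$ lies in one of them.

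Suppose now that $P^1$ and $P^2$ share fewer than $4m$ edges. They must meet, and their common part lies in a range of length $n$. Split $P^2$ at its last vertex in $\cT$ before the common part and at its first vertex in $\cT$ after it. The middle piece has $H^*>-Jb$, hence $H\ge-CJb$. One of the two other pieces then has $H\le-aJb/3$. It is edge-disjoint from $P^1$, which was excluded.
\end{proof}

\subsection{Insertion, proof of Proposition \ref{prop:unique}}

Suppose that $\Q(\tau<u)>0$ and $\Q(\tau>u+10\eps)>0$ for some $u$ and some $\eps>0$. Parameters will be chosen in the order $\eps_0$, $C_1$, $a$, $K$, $J$, $j$, $r$, $m'$, $i$.

\emph{Step 1: two kinds of levels.}
If $k$ is ballistic, then $k(t)\in(k-m,k]$ for all $t$ with $t-M\in(\ell(\gamma_k)-c_2m,\ell(\gamma_k)]$. Each $t$ arises in this way from at most $m$ indices. So a set of ballistic indices produces a set of levels whose measure is at least $c_2$ times its size. By Lemma \ref{lem:back}, the non-ballistic indices and the levels outside the range of $t$ are negligible as $j\to\infty$. Hence there is $\eps_0>0$, independent of $j$, such that for $m'$ large and then $i$ large,
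\begin{equation}\label{types}
\P\big(\bar\phi(k(t),m')<u+\eps\big)\ge\eps_0,\qquad\P\big(\bar\phi(k(t),m')>u+9\eps\big)\ge\eps_0 .
\end{equation}
Put $\eps_1=\eps_0^2/20$.

\emph{Step 2: inserting a slab.}
Let $\omega$ be the environment, labels included, and let $y=\gamma_{k(t)}$. Let $\omega^\circ$ be a fresh environment with law $G_s$. Define
\[
\omega'(e)=
\begin{cases}
\omega(e)&\text{if the level of $e$ is less than }t,\\
\omega^\circ(e-y)&\text{if it lies in }[t,t+\ell(Z)),\\
\omega(e-Z)&\text{otherwise.}
\end{cases}
\]
Given $(s,\zeta,t)$, the environment $\omega'$ is again i.i.d.\ with law $G_s$. The inserted slab contains $y+S$. Write $T=T_\omega(0,\zeta)$ and $T'=T_{\omega'}(0,\zeta+Z)$. All slab variables below are computed in $\omega^\circ$.

If $r_t=1$, then $\gamma$ provides paths from $0$ to $y$ and from $y+Z$ to $\zeta+Z$. Whatever the weights in the slab, their times are at most numbers $T_-,T_+$ with
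\[
T_-+T_+\le T+M\lambda_t .
\]
Thus $T'\le T+M\lambda_t+\ell(Z)+\Gamma_S$. If $r_t>1$, keep the parts of $\gamma$ below the layer, translate the parts above it by $Z$, and replace the runs by lattice-shortest connections. This gives $T'\le T+M\lambda_t+CJn\,r_t$.

By Lemmas \ref{lem:back} and \ref{lem:connect}, $\E(T'-T-\ell(Z))_+\le CJb$. By (A3), $\E(T'-T-\ell(Z))\to0$. Hence $\E|T'-T-\ell(Z)|\le CJb$. By Markov's inequality, with probability at least $1-\eps_1$,
\begin{equation}\label{typical}
r_t=1,\qquad\Gamma_S\le C_0Jb,\qquad T_-+T_++\ell(Z)\le T'+C_0Jb .
\end{equation}
Here $C_0$ depends on $\eps_1$ but not on $K$ or $J$. Apply Lemma \ref{lem:plant} with $C_1=4C_0$.

\emph{Step 3: the new geodesic collects the gain.}
Let $\omega^\bullet$ have the law of $\omega^\circ$ conditioned on $\cP$. By Harris's inequality and Strassen's theorem, we can couple them so that the weights of $\omega^\bullet$ are no larger, and the two agree outside $\cT$. Define $\omega''$ by inserting $\omega^\bullet$ instead of $\omega^\circ$. Let $\gamma''$ be its geodesic from $0$ to $\zeta+Z$, with time $T''$. On \eqref{typical},
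\[
T''\le T_-+T_++\ell(Z)+\Gamma_S-aJb\le T'-(a-2C_0)Jb<T' .
\]
So $\gamma''$ meets $y+\cT$. Let $P$ be its subpath from the first visit $y+p$ to the last visit $y+q$. The parts before and after $P$ have the same times $T_1,T_2$ in $\omega'$ and in $\omega''$. Therefore
\[
T'\le T_1+T^S(p,Z)+T_+,\qquad T'\le T_-+T^S(0,q)+T_2 .
\]
Adding these inequalities and using \eqref{typical}, we get $T_1+T_2+\ell(q-p)\ge T'-2C_0Jb$. Consequently, in $\omega''$,
\begin{equation}\label{gain}
H(P)=T''-T_1-T_2-\ell(q-p)\le-(a-C_1)Jb .
\end{equation}

Call an index $k$ of $\gamma''$ \emph{bad} if it is not ballistic or if $|\bar\phi(k,m)-\bar\phi(k,m')|>\eps$. For the original sequence, the expected number of bad indices divided by $N$ has a limit superior that tends to $0$ as $j\to\infty$, uniformly in $m'\ge m$. This follows from Lemma \ref{lem:back} and the ergodic theorem. Averaging over $t$, the expected number of bad indices at levels in $[t,t+\ell(Z)]$ is $o(Jn)$.

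The law of $(s,\zeta,t,\omega'')$ has density at most $2e^{J(I(a)+1)}$ with respect to that of $(s,\zeta,t,\omega')$, and this bound does not depend on $j$. Together with (A2), this shows that for large $j$, with probability at least $1-\eps_1$,
\begin{equation}\label{few}
\gamma''\text{ has at most $m/10$ bad indices in the slab.}
\end{equation}

A descent by $n$ inside the slab would create at least $m$ bad indices. So on \eqref{few} the path $P$ stays in $y+S$, at level distance at least $n$ from its faces. A ballistic index near the end of $P$ shows that $|P|\le CJn$. Thus $P-y$ lies in a deterministic box $B$ that does not depend on $i$.

\emph{Step 4: the long averages are unchanged.}
Let $k$ be a ballistic index of $\gamma''$ on $P$, and let $y''$ be the first visit of $\gamma''$ to the layer. This visit occurs at most $CJn$ steps before $k$. Hence $\|y-y''\|_1\le K'$ for some integer $K'$ that does not depend on $i$.

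The initial parts $\gamma[0,y]$ and $\gamma''[0,y'']$ are geodesics of the graph of edges with level less than $t$, on which $\omega=\omega''$. So they coincide up to some vertex and are disjoint afterwards. Follow $\gamma''$ to $y''$, then a lattice-shortest path to $y$, then $\gamma$. In $\omega$ this takes time at most $T+2MK'$.

If the separation takes place more than $(K'+1)r$ steps before $k(t)$, then one of the indices $k(t)-lr$, $1\le l\le K'+1$, is $(2MK',r)$-avoidable. By Proposition \ref{prop:anti}(2), this has probability at most $\eps_1$ when $r$ is large.

Outside this event, the separation vertex has level at least $t-M-M(K'+1)r$. Since $k$ is ballistic, the two sequences of statistics agree apart from a number of final terms bounded independently of $m'$ and $i$. For $m'$ large we obtain
\begin{equation}\label{transfer}
\big|\bar\phi_{\gamma''}(k,m')-\bar\phi_\gamma(k(t),m')\big|\le\eps .
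\end{equation}

\emph{Step 5: two copies.}
Take two independent copies of $(s,\zeta,t,\omega)$ and perform the construction for each. Since $s_i\to s_0$, we can couple the two environments $\omega^\bullet$ so that, with probability tending to one, both agree on a neighbourhood of $B$ with a single sample of $\P(\cdot\mid\cP)$.

With probability at least $\eps_0^2$, the first copy satisfies the first event of \eqref{types} and the second copy satisfies the second. The exceptional events of Steps 2--4 for the two copies, of the coupling, and of Lemma \ref{lem:plant}(2) have total probability at most $8\eps_1<\eps_0^2$. Consider an outcome with the two prescribed types and none of these exceptions.

After translation, the two paths $P$ are geodesics of the same subgraph of $S\cap B$, in the same environment. By \eqref{gain} and Lemma \ref{lem:plant}(2), they share a subpath with at least $4m$ edges. By \eqref{few}, it contains a window of $m$ edges, far from its ends, whose last index is not bad for either geodesic. The average of $\phi$ on this window is the same for both. The two averages $\bar\phi_{\gamma''}(k,m')$ therefore differ by at most $2\eps$. By \eqref{transfer}, the two averages $\bar\phi_\gamma(k(t),m')$ differ by at most $4\eps$. But they differ by more than $8\eps$. This contradiction proves Proposition \ref{prop:unique}.\qed

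\section{Differentiability of the time constant, proof of Theorem \ref{thm:time}}\label{sec:time}

Fix a coordinate vector $\mathbf e$ of the parameter space. Write $\partial$ for the corresponding derivative, and put $\psi_s=\partial f_s/f_s$.

\subsection{A formula for the derivative}

Let $\gamma$ be the geodesic from $0$ to $w$. Let $g_e\in[0,3M]$ be the increase of $T(0,w)$ when the edge $e$ is forbidden; it vanishes for $e\notin\gamma$. The variable $T(0,w)+g_e$ does not depend on $t_e$, and $\psi_s(t_e)$ is centred. Hence
\begin{equation}\label{russo}
\partial\,\E_sT(0,w)=-\E_s\sum_{e\in\gamma}\psi_s(t_e)g_e .
\end{equation}
Indeed, this is immediate for paths restricted to a finite box. Its integrated form passes to the limit by \eqref{kesten}.

For an edge $e$ of $\gamma$, take the subpath consisting of $e$ and the $R$ edges on each side. Let $g_e^R$ be the increase of the time between its endpoints when $e$ is forbidden and paths are restricted to sup-distance $L(R+1)+1$ from $e$. Then $g_e^R\in[0,3M]$.

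An optimal path avoiding $e$ can be chosen to differ from $\gamma$ by a single bypass. So if $g_e^R\ne g_e$, there are two possibilities. Either this bypass avoids the $R$ edges on one side of $e$, which gives a $(3M,R)$-avoidable index, or \eqref{exit} fails near $e$ with $r=R+1$. By Proposition \ref{prop:anti}(2) and \eqref{animal},
\begin{equation}\label{local}
\lim_{R\to\infty}\ \limsup_{s\to s_0,\ w\to\infty}\ \|w\|_1^{-1}\,\E_s\sum_{e\in\gamma}|g_e-g_e^R|=0 .
\end{equation}

\subsection{Convergence of the difference quotients}

Let $\mu(x)=1$. For sequences $\bar s_i\to s_0$, $h_i\downarrow0$ and $x_i\to x$, put
\[
D_i=h_i^{-1}\big(\mu_{G_{\bar s_i+h_i\mathbf e}}(x_i)-\mu_{G_{\bar s_i}}(x_i)\big).
\]
These quotients are bounded, by \eqref{russo}. We show that they have only one possible limit, whatever the sequences. This gives the existence of $\partial\mu_{G_s}(x)$ and its joint continuity in $(s,x)$. Homogeneity then covers all $x$.

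Let $s_i$ be uniform on $[\bar s_i,\bar s_i+h_i\mathbf e]$. Independently, let $\zeta_i$ be uniform among the lattice points of $N(x_i+[-h_i/i,h_i/i]^d)$. Keep $i$ fixed and let $N\to\infty$.

By \eqref{russo}, the quantity $-N^{-1}\E\sum_{e\in\gamma}\psi_{s_i}(t_e)g_e$ converges to the average of the difference quotient over the cube, which is $D_i+O(1/i)$.

By telescoping along coordinate lines, $\E[T(0,\zeta_i+Z)-T(0,\zeta_i)]$ converges to $\ell_i(Z)$. Here $\ell_i$ is the average of the spatial gradients of $\mu_{G_s}$ over the segment and the cube. By the continuity theorem \cite[Theorem 1.2]{GMPT}, every limit point $\ell$ of $(\ell_i)$ satisfies $\ell\le\mu$ and $\ell(x)=1$. So if $N=N_i$ grows fast enough, we obtain, along a subsequence, an admissible sequence with
\begin{equation}\label{quot}
D_i=-N_i^{-1}\,\E\sum_{e\in\gamma}\psi_{s_0}(t_e)g_e+o(1).
\end{equation}

Now take two families of quotients, with limits $D^1$ and $D^2$, and use the same $N_i$ for both. The equal mixture of the two admissible sequences is admissible, with the average of the two linear forms. Pass to a subsequence along which the measures $\Q^1,\Q^2$ exist for the statistics $t_e$ and $\psi_{s_0}(t_e)g_e^R$, for all $R$.

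By Proposition \ref{prop:unique} applied to the mixture, each statistic has the same constant average under $\Q^1$ and $\Q^2$. For the statistic $t_e$, (A1) says that this constant times the total mass equals $1$. So $\Q^1$ and $\Q^2$ have the same total mass. It follows that $N_i^{-1}\E\sum_{e\in\gamma}\psi_{s_0}(t_e)g_e^R$ has the same limit for both sequences. Letting $R\to\infty$ in \eqref{local} and using \eqref{quot}, we get $D^1=D^2$.

This proves Theorem \ref{thm:time}. Corollary \ref{cor} is the case $G_*=(\delta_a+\delta_b)/2$.\qed

\section{Differentiability of the Cheeger constant, proof of Theorem \ref{thm:cheeger}}\label{sec:cheeger}

We recall what we need from \cite{BLPR}; see also \cite[Section 2.2]{GMPT}. The right-boundary edges of a walk are the edges leaving one of its vertices on the right, strictly between the incoming and outgoing edges. The walk is \emph{right-most} if it uses each oriented edge at most once and contains no right-boundary edge. For $u,v\in\mathcal C_\infty$, let $\mathbf b(u,v)$ be the least number of open right-boundary edges of an open right-most walk from $u$ to $v$.

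The function $\mathbf b$ is subadditive up to an additive constant, and it is at most three times the chemical distance. Let $\tilde v$ be the point of $\mathcal C_\infty$ nearest to $v$. Then $\mathbf b(\tilde0,\widetilde{nx})/n$ converges to a norm $\beta_p(x)$. Let $W_p$ be the convex body with support function $\beta_p$, and let $\theta_p$ be the density of $\mathcal C_\infty$. The results of \cite{BLPR} and Wulff's theorem give
\begin{equation}\label{wulff}
\widehat W_p=\frac{W_p}{\sqrt{\Leb(W_p)}},\qquad\Phi(p)=\frac{\sqrt{2\Leb(W_p)}}{\theta_p}.
\end{equation}

Give a dual edge the passage time $1$ if it crosses an open edge, and $0$ otherwise. Let $\mu_p^*$ be the resulting time constant. The next identification has a counterpart on the triangular lattice in \cite{Yao}; we include the argument.

\begin{lemma}\label{lem:dual}
For $p>1/2$, $\beta_p=\mu_p^*$.
\end{lemma}

\begin{proof}
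The faces on the right of a right-most walk form a dual walk that crosses only right-boundary edges. Hence $\mu_p^*\le\beta_p$.

Conversely, fix a unit vector $x$ and $\eps>0$. By the chemical distance estimate of \cite{AP}, the following hold with probability tending to one. Within distance $\eps n$ of the segment $[0,nx]$, some path $\pi\subset\mathcal C_\infty$ joins the $\eps n$-neighbourhoods of the two ends. Also, any two points of $\mathcal C_\infty$ within $5\eps n$ of the same end are at chemical distance at most $C\eps n$.

Concatenate dual geodesics between closely spaced points at distance $2\eps n$ from the segment. With probability tending to one, this produces a simple dual circuit surrounding $\pi$, within distance $3\eps n$ of the segment, of time at most $2n\mu_p^*(x)+C\eps n$.

Let $\mathcal C$ be the open cluster of $\pi$ inside this circuit. The walk around the unbounded face of $\mathcal C$, with that face on its right, is open and right-most. Each of its open right-boundary edges crosses the dual circuit. The walk passes through vertices $u,v$ of $\mathcal C$ that are extremal in the directions $-x$ and $x$. These lie within $5\eps n$ of $0$ and $nx$ respectively. So
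\[
\mathbf b(u,v)+\mathbf b(v,u)\le2n\mu_p^*(x)+C\eps n .
\]
Subadditivity gives $\beta_p(x)\le\mu_p^*(x)+C\eps$.
\end{proof}

For $p\in(1/2,1)$ the dual law $(1-p)\delta_0+p\delta_1$ is useful. By Theorem \ref{thm:time}, $\partial_p\beta_p(x)$ exists and is jointly continuous. Let $\mathsf S_p$ be the surface area measure of $W_p$ on the unit circle. The symmetry of mixed areas gives
\[
\Leb(W_q)-\Leb(W_p)=\frac12\int(\beta_q-\beta_p)\,d(\mathsf S_p+\mathsf S_q).
\]
The measure $\mathsf S_q$ is weakly continuous in $q$, because $W_q$ is continuous in the Hausdorff distance. Therefore
\[
\frac d{dp}\Leb(W_p)=\int\partial_p\beta_p\,d\mathsf S_p ,
\]
and this is continuous in $p$. The function $\theta_p$ is positive and infinitely differentiable on $(1/2,1)$ \cite[Section 8.7]{Gr}. Both assertions of Theorem \ref{thm:cheeger} now follow from \eqref{wulff}.\qed

\begin{thebibliography}{99}
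\bibitem{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).
\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{Al} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997).
\bibitem{AP} P. Antal and A. Pisztora, On the chemical distance for supercritical Bernoulli percolation, \emph{Ann. Probab.} 24 (1996).
\bibitem{BGT} A.-L. Basdevant, J.-B. Gou\'er\'e and M. Th\'eret, First-order behavior of the time constant in Bernoulli first-passage percolation, \emph{Ann. Appl. Probab.} 32 (2022).
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, preprint (2023).
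\bibitem{BK93} J. van den Berg and H. Kesten, Inequalities for the time constant in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{BLPR} M. Biskup, O. Louidor, E. B. Procaccia and R. Rosenthal, Isoperimetry in two-dimensional percolation, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{CNN} V. H. Can, S. Nakajima and V. Q. Nguyen, Lipschitz-continuity of time constant in generalized first-passage percolation, arXiv:2312.03550.
\bibitem{CD} R. Cerf and B. Dembin, The time constant for Bernoulli percolation is Lipschitz continuous strictly above $p_c$, arXiv:2101.11858.
\bibitem{CK} J. T. Cox and H. Kesten, On the continuity of the time constant of first-passage percolation, \emph{J. Appl. Probab.} 18 (1981).
\bibitem{D1} B. Dembin, Regularity of the time constant for a supercritical Bernoulli percolation, arXiv:1803.03141.
\bibitem{D2} B. Dembin, Anchored isoperimetric profile of the infinite cluster in supercritical bond percolation is Lipschitz continuous, arXiv:1901.00367.
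\bibitem{GMPT} O. Garet, R. Marchand, E. B. Procaccia and M. Th\'eret, Continuity of the time and isoperimetric constants in supercritical percolation, arXiv:1512.00742.
\bibitem{Gr} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.
\bibitem{Ja} A. Jacquet, Geodesics in first-passage percolation cross any pattern, \emph{Electron. J. Probab.} 28 (2023).
\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.
\bibitem{Ke} H. Kesten, Aspects of first passage percolation, Lecture Notes in Math. 1180, Springer, 1986.
\bibitem{Ke93} H. Kesten, On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{KT} N. Kubota and M. Takei, Comparison of limit shapes for Bernoulli first-passage percolation, arXiv:2205.14355.
\bibitem{Ma} J. B. Martin, Linear growth for greedy lattice animals, \emph{Stochastic Process. Appl.} 98 (2002).
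\bibitem{OAI} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint (2026), github.com/openai/math.
\bibitem{PV} G. Paouris and P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).
\bibitem{Sh} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\bibitem{SZ} J. M. Steele and Y. Zhang, Nondifferentiability of the time constants of first-passage percolation, \emph{Ann. Probab.} 31 (2003).
\bibitem{Yao} C.-L. Yao, Limit of the Wulff crystal when approaching criticality for isoperimetry in 2D percolation, arXiv:2303.04401.
\end{thebibliography}

\end{document}
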